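# The Round Complexity of Locally Private Hypothesis Selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sample complexity of selecting among $k$ hypotheses under $\varepsilon$-local differential privacy, $\varepsilon\le 1$, for every number of rounds $t\ge2$. With a universal constant approximation factor, additive error $\alpha$ and failure probability $\beta$, it is
$$\Theta\!\left(\frac{k\,\big(\log^{(t)}k+\log(1/\beta)\big)}{\alpha^2\varepsilon^2}\right),$$
where $\log^{(t)}$ is the $t$-fold logarithm. Thus $\log^*k\pm O(1)$ rounds are necessary and sufficient for a linear number of samples. This settles a question of Pour, Ashtiani and Asoodeh, who asked whether $o(\log\log k)$ rounds suffice. For two rounds, the dependence on $k$ drops from $\tilde O(k^{9/8})$ to the optimal $k\log\log k$. For one round, we improve $\tilde O(k^{3/2})$ to $O(k^{1+\gamma})$ for every fixed $\gamma>0$, with approximation factor $O(1/\gamma)$. All results allow each user to have her own privacy parameter.

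## 1. Introduction

### 1.1 The problem

A server knows distributions $q_1,\dots,q_k$ on an arbitrary domain. Each user $u$ holds an independent sample from an unknown distribution $p$ and has a public privacy parameter $\varepsilon_u\in(0,1]$.

We use the standard sequentially interactive model. In each of $t$ rounds, the server picks users who have not yet spoken and assigns each a randomizer $K_u$ with
$$K_u(\cdot\mid x)\le e^{\varepsilon_u}K_u(\cdot\mid x')\quad\text{for all }x,x'.$$
These users answer simultaneously. The server's choices may depend on earlier rounds and on its own coins.

Let $d$ be total variation distance and $\mathrm{OPT}=\min_i d(p,q_i)$. A protocol has *factor* $C$ if, for every $p$, with probability at least $1-\beta$ it outputs $j$ such that
$$d(p,q_j)\le C\cdot\mathrm{OPT}+\alpha .$$
*Hypothesis selection* asks for a factor that is an absolute constant.

The *weight* of a set of users is $\sum_u\varepsilon_u^2$, and $W$ denotes the weight of all users. If everyone has the same $\varepsilon$, the number of samples is $W/\varepsilon^2$.

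### 1.2 Previous results

The table gives sample bounds in units of $1/(\alpha^2\varepsilon^2)$.

| Source | Rounds | Samples | Factor |
|---|---|---|---|
| Gopi et al. [GKK+], constant $\beta$ | $O(\log\log k)$ | $O(k\log k\log\log k)$ | 27 |
| Pour, Ashtiani, Asoodeh [PAA] | $O(\log\log k)$ | $O(k\log^2(1/\beta))$ | 9 |
| Kamath, Pour, Regehr, Woodruff [KPRW] | 1 | $O(k^{3/2}\sqrt{\log k}\,\log(k/\beta))$ | 13 |
| [KPRW] | $t$ | $O(t\,k^{1+1/(3^t-1)}\sqrt{\log k}\,\log(k/\beta))$ | 39 |

The known lower bounds are $\Omega(k)$ for any number of rounds [DR, GKK+] and $\Omega(k\log k)$ for one round [Ull, GKK+].

Gopi et al. also proved that near-linear cost requires $\Omega(\log\log k)$ rounds in the model of pairwise adversarial comparisons. Pour, Ashtiani and Asoodeh write: "It remains open whether a sample-optimal LDP algorithm can run in $o(\log\log k)$ rounds."

### 1.3 New results

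Put $\lg x=\max(1,\ln x)$, and let $\lg^{(t)}$ be its $t$-fold iterate. Let $\log^*k$ be the least $t$ with $\lg^{(t)}k=1$. Throughout, $k\ge2$, $0<\alpha\le1/8$ and $0<\beta\le1/3$. All implied constants are absolute.

**Theorem 1.** *Let $\Phi=k\,(\lg^{(t)}k+\ln(1/\beta))/\alpha^2$. There are absolute constants $c_1,c_2>0$ with the following properties.*

*(a) If $t\ge2$ and $W\ge c_1\Phi$, then for any $k$ hypotheses there is a protocol with at most $t$ rounds and factor $150$. Each user sends at most one bit.*

*(b) There are $k$ hypotheses such that, for every $t\ge1$, every $t$-round protocol with any finite factor requires $W\ge c_2\Phi$.*

**Corollary 2.** *The optimal weight $O(k\ln(1/\beta)/\alpha^2)$ is achievable in $\log^*k+O(1)$ rounds with factor $33$. For constant $\beta$, every protocol of weight $O(k/\alpha^2)$ needs $\log^*k-O(1)$ rounds.*

**Theorem 3.** *For every integer $s\ge1$ there is a one-round protocol with factor $4s-1$ that needs weight $O(s^2k^{1+1/s}\ln(k/\beta)/\alpha^2)$.*

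For $s=3$, Theorem 3 gives $\tilde O(k^{4/3})$ samples and factor 11, improving both parameters of the one-round result of [KPRW]. For $s=10$, it uses fewer samples in one round than [KPRW] use in two, with the same factor 39.

Two questions are not settled here. We do not know whether one round and $k\,\mathrm{polylog}\,k$ samples suffice for a universal constant factor. We also do not know whether the factor 9 of [PAA] is achievable in $O(\log^*k)$ rounds.

### 1.4 Approach and credit

Our handling of unequal privacy parameters follows the local closeness tester of Canonne and Sun [CS]. It fixes a family of sets whose probabilities jointly preserve distance. Each user answers one membership query by randomized response at her own privacy level. The answers are debiased separately and pooled into one statistic, to which $n$ users of privacy $\varepsilon$ contribute $n\varepsilon^2$.

Their sets form a Hadamard family, while ours are adapted to the hypotheses. Each answer is then pooled into the comparisons of many different pairs. This is how we avoid the comparison lower bound of [GKK+]. The protocol has two new components:

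- A **filter** reduces $n$ well-separated hypotheses to $O(n^{3/4})$ in one round, at cost $O(n\log n)$ (Section 4).
- A **finisher** selects from any list of $O(k/\log^3k)$ hypotheses in one round, at cost $O(k)$. It uses preliminary queries asked before the list is known (Section 5).

Domination among Scheffé sets comes from [KPRW]. The girth argument is the one used for greedy spanners [ADDJS], and Lemma 7 adapts path counting for fault-tolerant spanners [BDR]. Reserving a sample of hypotheses is an idea from [GKK+]. The iterated-logarithm schedule follows work on finding the most biased coin in few rounds [AAAK]. The choice among scales is Lepski's method [Lep].

## 2. Pooling randomized responses

For a pair $e=\{i,j\}$, write $d(e)=d(i,j)=d(q_i,q_j)$. For a function $g$ with values in $[0,1]$, write $q(g)=\int g\,dq$ and
$$\operatorname{gap}_g(e)=|q_i(g)-q_j(g)|.$$
We identify sets with their indicators. For all distributions $p,q$ we have $|p(g)-q(g)|\le d(p,q)$.

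For $i<j$, the *Scheffé set* $A_e$ is the set where the density of $q_i$ exceeds that of $q_j$. It satisfies $\operatorname{gap}_{A_e}(e)=d(e)$. So for any walk $e_1,\dots,e_r$ between the endpoints of $e$,
$$d(e)\le\sum_{l=1}^r\operatorname{gap}_{A_e}(e_l).\tag{1}$$

For $\eta\in(0,1]$, an *$\eta$-block* is a set of unused users of weight between $9/\eta^2$ and $10/\eta^2$. Each user has weight at most 1, so blocks can be formed greedily. It therefore suffices to bound the total weight a protocol uses.

**Lemma 4.** *An $\eta$-block that is asked about a set $A$ yields a private estimate $\hat p(A)$, using one bit per user. If $b$ disjoint blocks are asked about $A_1,\dots,A_b$, then for any fixed signs $\sigma_l$,*
$$\Pr\Big[\Big|\frac1b\sum_{l=1}^b\sigma_l\big(\hat p(A_l)-p(A_l)\big)\Big|>\eta\Big]\le2e^{-2b}.$$

*Proof.* User $u$ sends the bit $Y_u$ obtained by flipping her membership bit with probability $1/(e^{\varepsilon_u}+1)$. This is $\varepsilon_u$-private. The debiased value
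$$\tilde Y_u=\frac{(e^{\varepsilon_u}+1)Y_u-1}{e^{\varepsilon_u}-1}$$
has mean $p(A)$ and lies in an interval of length $\coth(\varepsilon_u/2)\le3/\varepsilon_u$.

For a block of weight $w$, put $\hat p(A)=\sum_u\varepsilon_u^2\tilde Y_u/w$. The squared ranges of its summands add up to at most $9/w\le\eta^2$. For the average of $b$ blocks they add up to at most $\eta^2/b$. Hoeffding's inequality gives the claim. ∎

Let $E$ be a set of pairs with thresholds $0\le\tau_e\le d(e)$. A set $A$ *covers* $e$ if $\operatorname{gap}_A(e)\ge\tau_e$. An *$M$-cover* of $E$, where $M\ge1$, is a probability distribution on sets under which every $e\in E$ is covered with probability at least $1/M$.

**Lemma 5.** *Let $n\ge2$ and $\eta,\delta\in(0,1]$. Suppose that $|E|\le n^2$ and $E$ has an $M$-cover. Then one round of weight $O(M\ln(n/\delta)/\eta^2)$ yields, for each $e\in E$, a $[0,1]$-valued function $g_e$ with $\operatorname{gap}_{g_e}(e)\ge\tau_e$ and a number $\hat g_e$. With probability at least $1-\delta$, all $e\in E$ satisfy $|\hat g_e-p(g_e)|\le\eta$.*

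*Proof.* Let $b=\lceil\ln(2n/\delta)\rceil$, and draw $\lceil16bM\rceil$ sets from the cover. By a Chernoff bound, a given pair is covered fewer than $b$ times with probability at most $e^{-2b}<n^{-2}$. So we can fix a list of this length that covers every pair at least $b$ times. Ask one $\eta$-block about each entry.

For $e=\{i,j\}$, take $b$ entries that cover $e$. Complement those with $q_i(A)<q_j(A)$, and replace their estimates by $1-\hat p(A)$. Let $g_e$ be the average of the resulting indicators and $\hat g_e$ the average of the estimates. Then $q_i(g_e)-q_j(g_e)\ge\tau_e$. By Lemma 4, the total failure probability is at most $2n^2e^{-2b}\le\delta$. ∎

Call $H\subseteq E$ *free* if no set $A_e$ with $e\in H$ covers a different pair of $H$. The next lemma is a known fact about fractional domination in digraphs; see [HLNT].

**Lemma 6.** *If every free subset of $E\neq\emptyset$ has at most $\kappa$ elements, then $E$ has a $2\kappa$-cover.*

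*Proof.* Join distinct $e,e'\in E$ if $A_e$ covers $e'$ or $A_{e'}$ covers $e$. This graph has independence number at most $\kappa$. By the Motzkin–Straus theorem [MS], two independent draws $e,e'$ from any distribution $x$ on its vertices are equal or adjacent with probability at least $1/\kappa$.

By symmetry, $A_e$ covers $e'$ with probability at least $1/(2\kappa)$. So for every $x$, some $A_e$ covers $x$-mass at least $1/(2\kappa)$. The minimax theorem gives the cover. ∎

We will also use a standard fact.

**(D)** *If $D>0$, a graph with $n$ vertices and at least $Dn$ edges has a nonempty subgraph of minimum degree at least $D$.*

Indeed, repeatedly deleting vertices of degree less than $D$ removes fewer than $Dn$ edges.

## 3. One round: proof of Theorem 3

Let $E$ consist of all pairs, with $\tau_e=d(e)/(2s-1)$.

A free set $H$, viewed as a graph, has no cycle of length at most $2s$. To see this, let $e$ be a longest edge of such a cycle. By (1), another edge $e'$ of the cycle satisfies $\operatorname{gap}_{A_e}(e')\ge d(e)/(2s-1)\ge\tau_{e'}$, contradicting freeness.

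Suppose $D=|H|/k>1$, and take the subgraph given by (D). At least $(D-1)^s$ paths of length $s$ start at any of its vertices, and their endpoints are distinct. Hence $(D-1)^s\le k$. In all cases $|H|\le2k^{1+1/s}$.

Apply Lemmas 6 and 5 with $\eta=\alpha/(4s)$ and $\delta=\beta$. Output an index $j$ minimizing
$$\sigma(j)=\max_e|q_j(g_e)-\hat g_e|.$$
Let $i^*$ attain OPT. With probability at least $1-\beta$ we have $\sigma(j)\le\sigma(i^*)\le\mathrm{OPT}+\eta$. If $j\ne i^*$, the function for the pair $\{i^*,j\}$ gives
$$\frac{d(i^*,j)}{2s-1}\le\sigma(i^*)+\sigma(j)\le2(\mathrm{OPT}+\eta).$$
Therefore $d(p,q_j)\le(4s-1)\mathrm{OPT}+\alpha$. ∎

## 4. The filter

In this section $\tau_e=d(e)/5$.

**Lemma 7.** *In any graph on $n$ hypotheses with at least $n^{3/2}$ edges, the Scheffé set of some edge covers at least $\sqrt n/36$ edges.*

*Proof.* Let $D=\sqrt n$. By (D), pass to a subgraph $G$ with $n'\le n$ vertices and minimum degree at least $D$. For $e\in G$, let $F_e$ be the set of edges of $G$ covered by $A_e$. Put $f=\max_e|F_e|$.

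Draw a walk $(x,u,v,y)$ as follows. The pair $(u,v)$ is a uniformly random oriented edge, and $x,y$ are independent uniform neighbors of $u,v$ respectively. There are at least $n'D$ oriented edges, so each walk has probability at most $1/(n'D^3)$. Call the walk *good* if

1. $d(x,u)\le d(u,v)$ and $d(v,y)\le d(u,v)$, and
2. neither $x$ nor $y$ is an endpoint of an edge of $F_{uv}$.

*Good walks are likely.* Order the edges by increasing length, breaking ties arbitrarily. Let $\xi$ be the rank of $uv$ among the edges at $u$, divided by $\deg u$. Define $\xi'$ in the same way at $v$. Condition 1 has probability at least $\mathbb E[\xi\xi']$.

Given $u$, the variable $\xi$ is uniform on $\{1/\deg u,2/\deg u,\dots,1\}$. Subtracting an independent uniform number in $[0,1/\deg u]$ gives a variable $U\le\xi$ that is uniform on $[0,1]$. Obtain $U'\le\xi'$ likewise. By Cauchy–Schwarz,
$$\mathbb E[\xi\xi']\ge\mathbb E[UU']=\tfrac14+\operatorname{Cov}(U,U')\ge\tfrac14-\tfrac1{12}=\tfrac16.$$
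The edges of $F_{uv}$ have at most $2f$ endpoints, so condition 2 fails with probability at most $4f/D$. Thus
$$\Pr[\text{good}]\ge\tfrac16-4f/D.$$

*Few good walks share their ends.* Fix $x,y$ joined by a good walk. Among the good walks from $x$ to $y$, choose $(x,u,v,y)$ with a longest middle edge $e=uv$. Let $(x,u',v',y)$ be any good walk from $x$ to $y$. Then
$$u,\ x,\ u',\ v',\ y,\ v$$
is a walk of five edges of $G$, each of length at most $d(e)$. By (1), one of them has gap at least $d(e)/5$ under $A_e$, so it lies in $F_e$. Four of the five touch $x$ or $y$ and are excluded by condition 2. Hence $u'v'\in F_e$.

So at most $2f$ good walks go from $x$ to $y$, and
$$\Pr[\text{good}]\le\frac{(n')^2\cdot2f}{n'D^3}\le\frac{2f}{D}.$$
The two bounds give $f\ge D/36$. ∎

**Lemma 8.** *There is an absolute constant $n_0\ge2$ such that the following holds. Among any $n\ge n_0$ hypotheses, one can discard at most $2n^{3/2}$ pairs so that the remaining pairs have a $300n$-cover.*

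*Proof.* Let $N=\lceil2n^{3/2}\rceil$. Let $\mathcal P$ be the polytope of vectors $x$, indexed by pairs, with $0\le x_e\le1$ and $\sum_ex_e=N$. It is nonempty for large $n$. We claim that for each $x\in\mathcal P$, some Scheffé set covers $x$-mass at least $\sqrt n/100$.

Suppose not. Keep each pair $e$ independently with probability $x_e$. By Chernoff bounds:

- fewer than $n^{3/2}$ pairs are kept with probability at most $e^{-n^{3/2}/4}$;
- some Scheffé set covers at least $\sqrt n/50$ kept pairs with probability at most $n^2e^{-\sqrt n/300}$.

For large $n$, some outcome avoids both events. This contradicts Lemma 7 and proves the claim.

By the minimax theorem, there is a distribution on Scheffé sets whose covering probabilities $\pi_e$ satisfy $\sum_ex_e\pi_e\ge\sqrt n/100$ for all $x\in\mathcal P$. Take $x$ to be the indicator of any $N$ pairs. One of these pairs has
$$\pi_e\ge\frac{\sqrt n}{100N}\ge\frac1{300n}.$$
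So at most $N-1$ pairs have $\pi_e<1/(300n)$. Discard them. ∎

**Lemma 9 (filter).** *Let $S$ be a set of $n\ge n_0$ hypotheses. One round of weight $O(n\ln(n/\delta)/\eta^2)$ produces $S'\subseteq S$ such that $|S'|\le3n^{3/4}$ always. With probability at least $1-\delta$, the set $S'$ contains every $i\in S$ satisfying*
$$d(i,j)>10\big(d(p,q_i)+\eta\big)\quad\text{for all }j\in S\setminus\{i\}.\tag{2}$$

*Proof.* Apply Lemma 5 to the pairs retained in Lemma 8. For each such pair $e$, eliminate the endpoint $i$ with larger $|q_i(g_e)-\hat g_e|$, breaking ties arbitrarily. Let $S'$ consist of the hypotheses that are never eliminated.

Every pair inside $S'$ was discarded in Lemma 8. Hence $\binom{|S'|}2\le2n^{3/2}$, and $|S'|\le1+2n^{3/4}\le 3n^{3/4}$.

Suppose that all estimates are accurate and that $i$ satisfies (2). Put $\rho=d(p,q_i)+\eta$. For a retained pair $e=\{i,j\}$, we have $|q_i(g_e)-\hat g_e|\le\rho$ and $\operatorname{gap}_{g_e}(e)>2\rho$. So $|q_j(g_e)-\hat g_e|>\rho$, and $i$ is not eliminated. ∎

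## 5. The finisher

Let $k\ge3$ and $L=\ln k$. For $\theta>0$, say that $A$ *$\theta$-splits* a pair $e$ if $\operatorname{gap}_A(e)\ge\theta$.

Build a family $\mathcal F_\theta$ greedily, starting from the empty family. While some Scheffé set $\theta$-splits at least $kL$ pairs that no current member $\theta$-splits, add that set. There are fewer than $k^2$ pairs, so
$$|\mathcal F_\theta|\le k/L.$$
This family does not depend on any data.

**Lemma 10.** *Let $S\subseteq[k]$ satisfy $|S|\le2k/L^3$, and suppose that no member of $\mathcal F_\theta$ $\theta$-splits a pair inside $S$. Then the pairs $e$ inside $S$ with $d(e)\ge6\theta$ have an $(8k/L)$-cover for the thresholds $\tau_e=\theta$.*

*Proof.* We may assume that such pairs exist. By the stopping rule, every Scheffé set $\theta$-splits fewer than $kL$ pairs inside $S$.

Put $\ell=|S|$. Let $H$ be a free set and $D=|H|/\ell$. By (1), $H$ has no cycle of length at most 7. Suppose that $D>1$, and pass to a subgraph of minimum degree at least $D$.

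Fix an edge $e=uv$ of this subgraph and put $f(i)=q_i(A_e)$. Name the endpoints so that $f(u)-f(v)\ge6\theta$, and let $c=(f(u)+f(v))/2$. Since $H$ is free, $f$ changes by less than $\theta$ along every other edge of $H$.

At least $(D-1)^2$ paths of length two start at $u$ and avoid $e$. Their endpoints are distinct, and each has
$$f>f(u)-2\theta\ge c+\theta.$$
In the same way, at least $(D-1)^2$ vertices have $f<c-\theta$.

At least half of $S$ has $f\le c$, or at least half has $f\ge c$. In either case, $A_e$ $\theta$-splits at least $(D-1)^2\ell/2$ pairs inside $S$. Hence $(D-1)^2<2kL/\ell$, and
$$|H|\le\ell+\sqrt{2kL\ell}\le4k/L.$$
This bound also holds when $D\le1$. Now apply Lemma 6. ∎

**Lemma 11 (finisher).** *Let $\eta\in(0,1]$ and $\delta\in(0,1/3]$. There is a procedure with two batches of queries and total weight $O(k\ln(1/\delta)/\eta^2)$ such that:*

- *The first batch is fixed in advance.*
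- *The second batch depends on the first answers and on a nonempty list $T\subseteq[k]$ with $|T|\le2k/L^3$. The list may be chosen after the first batch.*
- *With probability at least $1-\delta$, the output $j\in T$ satisfies $d(p,q_j)\le13.4\rho+6\eta$, where $\rho=\min_{i\in T}d(p,q_i)$.*

*Proof.* For integers $h\ge0$, let $\theta_h=1.01^h\eta$ and $\delta_h=2^{-h-2}\delta$. Let $h_{\max}$ be the largest $h$ with $\theta_h\le1$. Do the following in parallel for all $h\le h_{\max}$.

*First batch.* Estimate $p(A)$ for all $A\in\mathcal F_{\theta_h}$ to within $\theta_h/100$, with total failure probability at most $\delta_h$. By Lemma 4, $\lceil\ln(2k/\delta_h)\rceil$ blocks per set suffice.

*Second batch.* Let
$$S_h=\{i\in T:\ |q_i(A)-\hat p(A)|<\theta_h/2\ \text{ for all }A\in\mathcal F_{\theta_h}\}.$$
This set always satisfies the assumptions of Lemma 10 at scale $\theta_h$. Apply Lemma 5 to the resulting cover, with accuracy $\theta_h/100$ and failure probability $\delta_h$. Let $P_h$ consist of the $i\in S_h$ with $|q_i(g_e)-\hat g_e|<\theta_h/2$ for all the functions $g_e$ obtained at this scale.

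Any two members of $P_h$ are at distance less than $6\theta_h$. Otherwise their pair would have a function with gap at least $\theta_h$, and they could not both pass its test.

*Output.* Take the least $h\le h_{\max}$ for which $P_h\cap\dots\cap P_{h_{\max}}$ is nonempty, and output a member of this intersection. If there is no such $h$, output any member of $T$.

*Weight.* Since $L=\ln k$, the total weight is
$$O\Big(\sum_{h\ge0}\frac kL\cdot\frac{\ln(k/\delta_h)}{\theta_h^2}\Big)
=O\Big(\frac k{\eta^2}\sum_{h\ge0}\frac{1+h+\ln(1/\delta)}{1.01^{2h}}\Big)
=O\Big(\frac{k\ln(1/\delta)}{\eta^2}\Big).$$

*Correctness.* All estimates are accurate except with probability $2\sum_h\delta_h\le\delta$. Assume that they are accurate.

Let $i^\circ\in T$ attain $\rho$. Let $h^\circ\ge0$ be least with $0.49\,\theta_{h^\circ}>\rho$. Then
$$\theta_{h^\circ}\le\max(\eta,\ 1.01\rho/0.49),$$
and $i^\circ\in P_h$ whenever $h^\circ\le h\le h_{\max}$.

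If $h^\circ\le h_{\max}$, the output $j$ lies in $P_{h^\circ}$, so $d(i^\circ,j)<6\theta_{h^\circ}$. If $h^\circ>h_{\max}$, the same inequality holds because $\theta_{h^\circ}>1$. Therefore
$$d(p,q_j)\le\rho+6\theta_{h^\circ}\le13.4\rho+6\eta.\qquad∎$$

## 6. The protocol

### Proof of Theorem 1(a)

If $k$ is below an absolute constant, use Theorem 3 with $s=1$. So assume that $k$ is large. We may also assume $t\le\log^*k\le L$, since additional rounds do not change $\Phi$. Set
$$\eta=\alpha/150,\qquad m=\lceil L^4\rceil,\qquad\lambda_r=\lg^{(r)}k.$$
Let $i^*$ attain OPT.

**Preparation, without data.** Let $\mathcal N(i)$ consist of the $m$ other hypotheses nearest to $q_i$, with ties broken arbitrarily. A list of $\lceil(k/m)\ln k\rceil$ independent uniform indices misses a given $\mathcal N(i)$ with probability less than $1/k$. So we can fix a *reserve* $R$ that meets every $\mathcal N(i)$ and has
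$$|R|\le k/L^3+1.$$

Say that $i$ and $j$ *conflict* if $j\in\mathcal N(i)$ or $i\in\mathcal N(j)$. Any $v$ hypotheses span at most $mv$ conflicts. By Turán's theorem, they include at least $v/(2m+1)$ hypotheses with no conflicts among them. So for any $n$, any list can be split greedily into conflict-free groups of size exactly $n$ and a remainder of size less than $(2m+1)n$.

**Rounds $r=1,\dots,t-1$.** Initially all hypotheses are active. In round $r$:

1. Split the active list into conflict-free groups of size $n_r=\lceil(n_0\lambda_{t-r})^{12}\rceil$, and set the remainder aside.
2. Run the filter on every group, with accuracy $\eta$ and failure parameter $2^{-r-1}\beta$.
3. Keep only the survivors active.

In round 1, also ask the first batch of Lemma 11, with $\delta=\beta/2$.

**Round $t$.** Let $T$ be the union of $R$, the active list and all the remainders. Complete the finisher on $T$ and return its output.

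**List size.** Let $k_r$ be the number of active hypotheses after round $r$, with $k_0=k$. Since $3n_r^{-1/4}\le1/(2\lambda_{t-r}^3)$, we have
$$k_r\le k\,2^{-r}\lambda_{t-r}^{-3}\qquad(1\le r\le t-1).\tag{3}$$
In particular, $k_{t-1}\le k/(2L^3)$. The remainders contain at most $t(2m+1)\max_rn_r=O(L^{17})$ hypotheses. So $|T|\le2k/L^3$ for large $k$, as Lemma 11 requires.

**Weight.** We have $\ln n_r=O(\lambda_{t-r+1})$. So the filters in round $r$ use weight
$$O\big(k_{r-1}\,(\lambda_{t-r+1}+r+\ln(1/\beta))/\eta^2\big).$$
For $r=1$ this is $O(\Phi)$. For $r\ge2$, (3) bounds it by $O(k2^{-r}(r+\ln(1/\beta))/\eta^2)$. These terms sum to $O(k\ln(1/\beta)/\alpha^2)$, which also bounds the weight of the finisher. All these bounds hold for every sequence of answers.

**Correctness.** We claim that, with probability at least $1-\beta/2$,
$$\min_{i\in T}d(p,q_i)\le11\,\mathrm{OPT}+10\eta.\tag{4}$$
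If some member of $R$ is within $10(\mathrm{OPT}+\eta)$ of $q_{i^*}$, then (4) follows from the triangle inequality.

Otherwise, since $R$ meets $\mathcal N(i^*)$, every $j\notin\mathcal N(i^*)\cup\{i^*\}$ has $d(i^*,j)>10(\mathrm{OPT}+\eta)$. So $i^*$ satisfies (2) in every conflict-free group that contains it. It belongs to at most one group per round. Hence it is eliminated with probability at most $\sum_{r\ge1}2^{-r-1}\beta=\beta/2$. If it is not eliminated, it lies in $T$. This proves the claim.

By (4) and Lemma 11, with probability at least $1-\beta$ the output satisfies
$$d(p,q_j)\le13.4\,(11\,\mathrm{OPT}+10\eta)+6\eta\le150\,\mathrm{OPT}+\alpha.$$
Each user answers at most one query, by randomized response with her own parameter. So the protocol is private. ∎

### The upper bound in Corollary 2

Again assume that $k$ is large. Run the filtering rounds above with $t=\log^*k$, but with $m=\lceil k^{0.6}\rceil$. Continue filtering with group size $\lceil k^{0.04}\rceil$ until at most $k^{0.6}$ hypotheses are active. The active list and the remainders then form a set $Q'$ of size at most $k^{0.65}$.

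If $|Q'|>k^{0.4}$, repeat the preparation inside $Q'$ with $m=\lceil k^{0.25}\rceil$, obtaining a second reserve. Filter $Q'$ with group size $\lceil k^{0.04}\rceil$ until at most $k^{0.4}$ hypotheses are active. Replace $Q'$ by these hypotheses together with the new remainders.

Each extra round multiplies the size of the active list by at most $3k^{-0.01}$, so there are $O(1)$ extra rounds. Divide a failure probability of $\beta/4$ equally among them. Each acts on at most $k/L^3$ hypotheses, so it uses weight $O(k\ln(1/\beta)/\alpha^2)$.

Let $T$ be the union of $Q'$ and the reserves. It has size $O(k^{0.4}L)$. By the same argument as before, (4) holds except with probability $3\beta/4$. Apply Theorem 3 to $T$ with $s=1$, error $\alpha/2$ and failure probability $\beta/4$. This uses weight $O(k\ln(1/\beta)/\alpha^2)$ and gives total error at most
$$33\,\mathrm{OPT}+30\eta+\alpha/2\le33\,\mathrm{OPT}+\alpha.\qquad∎$$

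## 7. The lower bound: proof of Theorem 1(b)

We use the standard family with one biased coordinate, as in [Ull]. Let $a=4\alpha\le1/2$. Let $q_0$ be uniform on $\{\pm1\}^k$, and put
$$q_i(x)=2^{-k}(1+ax_i),\qquad i=1,\dots,k.$$
Distinct hypotheses are at distance $2\alpha$. So when $p=q_i$, a protocol with any finite factor must output $i$ with probability at least $1-\beta$.

Include the server's coins at the start of the transcript. For $0\le i\le k$, let $\mathbb P_i$ be the law of the transcript when $p=q_i$, and let $\mathbb E_i$ be the corresponding expectation.

### One message

Fix the history and a user $u$ who speaks in the current round. Her sample is independent of the history. Let $\bar K_u$ be the law of her message under $q_0$, and define
$$h_z(x)=\frac{dK_u(\cdot\mid x)}{d\bar K_u}(z),\qquad\varphi_{u,i}(z)=\mathbb E_{x\sim q_0}[x_ih_z(x)].$$
Under $q_i$, her message has density $1+a\varphi_{u,i}$ with respect to $\bar K_u$. Also $|\varphi_{u,i}|\le1$ and $\int\varphi_{u,i}\,d\bar K_u=0$.

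Privacy gives $e^{-\varepsilon_u}\le h_z\le e^{\varepsilon_u}$. The coordinates $x_i$ are orthonormal and have mean zero under $q_0$. So Bessel's inequality gives, for almost every $z$,
$$\sum_{i=1}^k\varphi_{u,i}(z)^2\le\mathbb E_{x\sim q_0}(h_z(x)-1)^2\le(e^{\varepsilon_u}-1)^2\le3\varepsilon_u^2.\tag{5}$$

Put $B=120a^2W/k$. We will show that $\ln(1/\beta)\le B$ and $\lg^{(t)}k\le36B$. Together these give $W=\Omega(\Phi)$.

### The confidence term

For $|y|\le1/2$ we have $-\ln(1+y)\le-y+y^2$. The chain rule and (5) therefore give
$$\sum_{i=1}^k\mathrm{KL}(\mathbb P_0\|\mathbb P_i)\le3a^2W.$$

For all but at most one $i$, the event that the output differs from $i$ has $\mathbb P_0$-probability at least $1/2$. Its $\mathbb P_i$-probability is at most $\beta$. For these $i$, data processing gives
$$\mathrm{KL}(\mathbb P_0\|\mathbb P_i)\ge\frac12\ln\frac1{4\beta(1-\beta)}\ge\frac1{20}\ln\frac1\beta.$$
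The last inequality holds at $\beta=1/3$, and the difference of its two sides is decreasing on $(0,1/3]$. Since $k-1\ge k/2$, we obtain $B\ge\ln(1/\beta)\ge1$.

### The round term

Let $Z_{r,i}$ be the likelihood ratio of $\mathbb P_i$ to $\mathbb P_0$ for the messages of round $r$, given the history. Put $\Lambda_{r,i}=Z_{1,i}\cdots Z_{r,i}$ and $\Lambda_{0,i}=1$. Define
$$V_{r,i}=a^2\sum_{u\text{ in round }r}\int\varphi_{u,i}^2\,d\bar K_u.$$
This quantity is determined before round $r$, and (5) gives $\sum_iV_{r,i}\le Bk$. The messages within a round are conditionally independent, so
$$\mathbb E_i[Z_{r,i}\mid\text{history}]=\prod_{u\text{ in round }r}\Big(1+a^2\!\int\varphi_{u,i}^2\,d\bar K_u\Big)\le e^{V_{r,i}}.\tag{6}$$

Define numbers by $T_0=1$ and, for $r\ge1$,
$$\delta_r=\frac{2^{-r}}6,\qquad y_r=\frac{BT_{r-1}}{\delta_r},\qquad T_r=\frac{T_{r-1}e^{y_r}}{\delta_r}.$$
Draw $I$ uniformly from $[k]$ and run the protocol on $q_I$. By a change of measure,
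$$\mathbb E\big[V_{r,I}\mathbf 1\{\Lambda_{r-1,I}\le T_{r-1}\}\big]
=\frac1k\sum_i\mathbb E_0\big[\Lambda_{r-1,i}V_{r,i}\mathbf 1\{\Lambda_{r-1,i}\le T_{r-1}\}\big]\le BT_{r-1}.$$
By this bound, (6) and Markov's inequality, each of the following two events has probability at most $\delta_r$:
$$\{\Lambda_{r-1,I}\le T_{r-1}\text{ and }V_{r,I}>y_r\},\qquad\{Z_{r,I}>e^{V_{r,I}}/\delta_r\}.$$
If none of these events occurs for $r\le t$, then induction gives $\Lambda_{t,I}\le T_t$. Hence
$$\Pr[\Lambda_{t,I}>T_t]\le2\sum_{r\ge1}\delta_r=\tfrac13.$$
On the other hand,
$$\Pr[\text{output}=I,\ \Lambda_{t,I}\le T_t]\le\frac{T_t}k\sum_i\mathbb P_0[\text{output}=i]=\frac{T_t}k.$$
The success probability is at least $2/3$, so $T_t\ge k/3$. In particular, $3y_{t+1}\ge k$.

Finally, $y_r\ge1/\delta_r$, and $6y^2\le e^{2y}$ for all $y\ge0$. Therefore
$$3y_{r+1}=\frac{6y_re^{y_r}}{\delta_r}\le6y_r^2e^{y_r}\le e^{3y_r}.$$
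Applying $\lg$ a total of $t$ times to $k\le3y_{t+1}$ gives
$$\lg^{(t)}k\le3y_1=36B.$$
This proves Theorem 1(b). ∎

If $W=O(k/\alpha^2)$, then $\lg^{(t)}k=O(1)$, so $t\ge\log^*k-O(1)$. This completes the proof of Corollary 2.

## References

- **[AAAK]** A. Agarwal, S. Agarwal, S. Assadi, S. Khanna. Learning with limited rounds of adaptivity: coin tossing, multi-armed bandits, and ranking from pairwise comparisons. COLT 2017.
- **[ADDJS]** I. Althöfer, G. Das, D. Dobkin, D. Joseph, J. Soares. On sparse spanners of weighted graphs. *Discrete & Computational Geometry*, 1993.
- **[BDR]** G. Bodwin, M. Dinitz, C. Robelle. Partially optimal edge fault-tolerant spanners. arXiv:2102.11360.
- **[CS]** C. L. Canonne, Y. Sun. Private distribution testing with heterogeneous constraints: your epsilon might not be mine. arXiv, 2023.
- **[DR]** J. Duchi, R. Rogers. Lower bounds for locally private estimation via communication complexity. COLT 2019.
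- **[GKK+]** S. Gopi, G. Kamath, J. Kulkarni, A. Nikolov, Z. S. Wu, H. Zhang. Locally private hypothesis selection. COLT 2020. arXiv:2002.09465.
- **[HLNT]** A. Harutyunyan, T.-N. Le, A. Newman, S. Thomassé. Domination and fractional domination in digraphs. *Electronic Journal of Combinatorics*, 2018.
- **[KPRW]** G. Kamath, A. F. Pour, M. Regehr, D. P. Woodruff. Query-efficient locally private hypothesis selection via the Scheffé graph. NeurIPS 2025. arXiv:2509.16180.
- **[Lep]** O. V. Lepski. On a problem of adaptive estimation in Gaussian white noise. *Theory of Probability and Its Applications* 35, 1990.
- **[MS]** T. S. Motzkin, E. G. Straus. Maxima for graphs and a new proof of a theorem of Turán. *Canadian Journal of Mathematics*, 1965.
- **[PAA]** A. F. Pour, H. Ashtiani, S. Asoodeh. Sample-optimal locally private hypothesis selection and the provable benefits of interactivity. COLT 2024. arXiv:2312.05645.
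- **[Ull]** J. Ullman. Tight lower bounds for locally differentially private selection. arXiv:1802.02638.
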